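\documentclass{amsart}
\title{Failure of algebraicity for Green functions on surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\Mat}{{\mathrm{Mat}}}
\newcommand{\sgn}{{\mathrm{sgn}}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[subsubsection]{Proposition}
\newtheorem{Lemma}[subsubsection]{Lemma}

\begin{document}
\begin{abstract}
We show that on the fundamental group of a closed orientable surface of genus at least two, almost every symmetric random walk with a given sufficiently large finite support has a transcendental Green function. In fact the Green function satisfies no linear differential equation with polynomial coefficients. Thus Aomoto's algebraicity theorem for free groups does not extend to surface groups. We also give an explicit example with integer coefficients.
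\end{abstract}
\maketitle
\tableofcontents

\section{Statement of the main results and introduction}

A power series is called {\em D-finite} if it satisfies a nontrivial homogeneous linear differential equation with coefficients in $\CC[t]$. Every algebraic series is D-finite. We prove the following.

\begin{Theorem}\label{Theorem:Main}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $h\geq 2$. There is a finite set $S_0\subset\Gamma$ with the following property. Let $G$ be any group containing $\Gamma$, and let $S\subset G$ be a finite symmetric set containing $S_0$. Then for Lebesgue-almost every symmetric probability measure $\mu$ on $S$, the Green function
$$\sum_{n=0}^\infty \mu^{*n}(1)\,t^n$$
is not D-finite. In particular it is transcendental over $\CC(t)$.
\end{Theorem}

To be more specific we use the presentation
\begin{equation}\label{equation:Presentation}
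\Gamma=\langle a_1,\dots,a_{2h}\mid a_1\cdots a_{2h}\,a_1^{-1}\cdots a_{2h}^{-1}\rangle,
\end{equation}
and throughout the paper we put
$$q=4h,\qquad \Sigma=\{a_1^{\pm1},\dots,a_{2h}^{\pm1}\},\qquad A=\sum_{\sigma\in\Sigma}\sigma\in\ZZ[\Gamma],\qquad a=a_1.$$
For $S_0$ one may take the ball of radius $3$ with respect to $\Sigma$. The conclusion holds for every $\mu$ which is generic in the sense of \S\ref{subsubsection:Generic} below.

Let $\tau$ denote the coefficient of the identity in a group algebra. Our second result involves no generic parameters.

\begin{Theorem}\label{Theorem:Integer}
Let $N=q+1$ and
$$P=\left[\begin{array}{cc}A&1\\0&N(1+a)\end{array}\right]\in\Mat_2(\ZZ[\Gamma]).$$
Then $\sum_{n=0}^\infty\tau(P^n(1,2))\,t^n\in\ZZ[[t]]$ is not D-finite. Moreover, let $\mathfrak{S}_3$ be the symmetric group on three letters. There are a probability measure $\mu$ on $\Gamma\times\mathfrak{S}_3$, with rational weights and finite generating support, and an element $\gamma$ of that group, such that $\sum_{n=0}^\infty\mu^{*n}(\gamma)t^n$ is not D-finite.
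\end{Theorem}

Both results come from the behavior of the simple random walk along a geodesic.

\begin{Theorem}\label{Theorem:Ray}
Fix $0<z<1/q$ and put $g_n(z)=\tau(a^{-n}(1-zA)^{-1})$. Then $\sum_{n=0}^\infty g_n(z)s^n$ extends to a meromorphic function of $s\in\CC$ with infinitely many poles.
\end{Theorem}

The background is as follows. Aomoto \cite{Aomoto} proved algebraicity of Green functions on free groups. Woess \cite{Woess} proved it for every finitely supported random walk on a virtually free group. It holds also for matrices over the complex group algebra of a free group; see \cite{Sauer} and \cite{Kontsevich}. Anderson \cite{Anderson} proved a far-reaching version for free random variables with algebraic laws.

Surface groups are the first case in which to ask whether algebraicity persists beyond tree-like geometry. Random walks on them have been much studied. See \cite{BCCH} for estimates of the spectral radius. Gou\"{e}zel and Lalley \cite{GouezelLalley} proved that the return probabilities of aperiodic symmetric finitely supported irreducible walks are asymptotic to $CR^{-n}n^{-3/2}$. This is the same behavior as on a free group, and it is compatible with algebraicity. For a recent account of spectral measures on groups, see \cite{Bordenave}.

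Nonalgebraic Green functions are known on $\ZZ^2$, on certain linear groups containing products of free groups \cite{GarrabrantPak}, and on many amenable groups \cite{BellMishna}. Distorted subgroups were used in \cite{GKS} to obstruct a related property of the word problem, for example in hyperbolic $3$-manifold groups. None of these mechanisms is present in $\Gamma$, whose subgroups of infinite index are free and whose finitely generated subgroups are undistorted. To our knowledge, no finitely supported walk on $\Gamma$, and no matrix over $\CC[\Gamma]$, was known to have a transcendental Green function. Theorem \ref{Theorem:Main} settles in the negative the question whether Aomoto's theorem extends to $\Gamma$, even with ``algebraic'' weakened to ``D-finite.''

Together with known results on surface subgroups, the theorem gives a converse to the result of Woess within several classes of groups.

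\begin{Corollary}\label{Corollary:Converse}
Let $G$ be a finitely generated Coxeter group, a limit group, or the fundamental group of a closed orientable $3$-manifold. Then $G$ is virtually free if and only if every finitely supported symmetric probability measure on $G$ has an algebraic Green function.
\end{Corollary}

Our method shares two tools, linearization and block inversion, with \cite{Anderson}. There, a problem is first linearized. Block inversion and self-similarity then show that the Green function along a ray is given by the powers of one finite matrix, and this closes up a system of equations. We apply the same block inversion along an invariant geodesic in $\Gamma$. The finite matrix is replaced by a Hankel matrix of infinite rank, and the finitely many decay rates by infinitely many. Linearization then puts the generating function along the ray back inside an ordinary Green function, where the decay rates appear as poles.

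Several further ideas are borrowed. The positivity of minors that we use is due to Fomin \cite{Fomin}, following work on planar electrical networks \cite{CIM}. Twisting an operator by an exponential weight goes back to \cite{CombesThomas}. The poles in Theorem \ref{Theorem:Ray} are discrete relatives of the resonances of a hyperbolic cylinder \cite{Borthwick}. Our restriction lemma for multivalued functions is a special case of results of Khovanskii \cite{Khovanskii}. We prove the forms of these results that we need.

We do not decide whether the single series $\sum_n\tau(A^n)t^n$ is transcendental, nor whether the spectral radius of the simple random walk is. We also have no example on $\Gamma$ itself of a symmetric measure with rational weights and transcendental Green function.

The paper is arranged as follows. In \S\ref{section:Reduction} we deduce all the results above from two propositions. The first is proved in \S\ref{section:Axis}, \S\ref{section:Continuation} and \S\ref{section:Poles}, which use planarity, negative curvature and convexity, in that order. The second is proved in \S\ref{section:Specialization}.

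\section{Background and a reduction of the proofs}\label{section:Reduction}

We fix notation, state two propositions, and show that they suffice.

\subsection{The Cayley graph and its axis}

\subsubsection{The tiling}
The presentation \eqref{equation:Presentation} describes the surface obtained by identifying opposite sides of a $q$-gon. Take this polygon to be regular and hyperbolic, with angles $2\pi/q$, and let $\ell$ be its side length. The Cayley graph, with edges $\{x,x\sigma\}$ for $x\in\Gamma$ and $\sigma\in\Sigma$, becomes the $1$-skeleton of the regular tiling of the hyperbolic plane with $q$ such polygons at each vertex. The group acts on the left by orientation-preserving isometries.

\subsubsection{The axis}
Reading the corners of the relator, one finds that the edges at each vertex occur in the cyclic order
$$a_1,\;a_2^{-1},\;a_3,\;\dots,\;a_{2h}^{-1},\;a_1^{-1},\;a_2,\;a_3^{-1},\;\dots,\;a_{2h}.$$
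The edges $a$ and $a^{-1}$ are opposite. Hence the vertices $a^n$, $n\in\ZZ$, and the edges between them form a geodesic, which we call the {\em axis}. We use the upper half-plane model in which the axis is the imaginary axis, the vertex $1$ is at $\mathrm{i}$, and $a$ acts by $w\mapsto e^\ell w$. Reflection in the axis preserves the tiling, as does reflection in any edge.

\subsubsection{Generating functions}
The series $g_n(z)$ of Theorem \ref{Theorem:Ray} makes sense for $n\in\ZZ$ and complex $|z|<1/q$. It is the sum of $z^{|\pi|}$ over all walks $\pi$ from $1$ to $a^n$, where $|\pi|$ denotes length. Such walks have length at least $|n|$, and they can be reversed. Thus
\begin{equation}\label{equation:Decay}
g_{-n}=g_n,\qquad |g_n(z)|\leq\frac{(q|z|)^{|n|}}{1-q|z|}.
\end{equation}
Consequently
$$F(z,s)=\sum_{n=0}^\infty g_n(z)s^n$$
is holomorphic in the region $q|z|<1$, $q|zs|<1$. For $q|z|<1$ and $|s|<1$, computing in the Banach algebra $\ell^1(\Gamma)$, we have
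\begin{equation}\label{equation:Product}
F(z,s)=\tau\left((1-zA)^{-1}(1-sa)^{-1}\right).
\end{equation}

\subsection{Tame germs and generic measures}

\subsubsection{Tame germs}
Let $f$ be holomorphic near a point $p\in\CC^m$. We call $f$ {\em tame at $p$} if there are a neighborhood $\Omega$ of $p$ and a nonzero polynomial $Q$ such that $f$ can be analytically continued along every path in $\{Q\neq0\}$ which starts in $\Omega$. A convergent D-finite series in one variable is tame at $0$: take for $Q$ the leading coefficient of its differential equation.

\begin{Lemma}\label{Lemma:NotTame}
Let $f$ be meromorphic on a connected open subset of $\CC$ containing $0$. If $f$ is holomorphic at $0$ and has infinitely many poles, then $f$ is not tame at $0$.
\end{Lemma}
\proof Given $Q$ and $\Omega$, choose a pole which is not a zero of $Q$. It can be reached from $\Omega$ by a path in the domain of $f$ avoiding the other poles and the zeros of $Q$. Continuation along this path is impossible. \qed

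\subsubsection{Generic measures}\label{subsubsection:Generic}
Let $S$ be a finite symmetric subset of a group $G$. Let $V_S$ be the space of elements $x=\sum_{\gamma\in S}x_\gamma\gamma\in\CC[G]$ with $x_\gamma=x_{\gamma^{-1}}$. It has one coordinate for each set $\{\gamma,\gamma^{-1}\}\subset S$, and it contains the symmetric probability measures on $S$.

We call such a measure {\em generic} if it is not a zero of any nonzero homogeneous polynomial on $V_S$ with rational coefficients. Almost every measure is generic. For an explicit example, take the coordinates proportional to $e^{\sqrt2},e^{\sqrt3},e^{\sqrt5},\dots$ and apply the Lindemann--Weierstrass theorem.

The function $\phi_n(x)=\tau(x^n)$ is a homogeneous polynomial of degree $n$ on $V_S$ with integer coefficients. For $\|x\|_1<1$ put
$$\Phi(x)=\sum_{n=0}^\infty\phi_n(x)=\tau\left((1-x)^{-1}\right).$$
The Green function of $\mu$ is $\Phi(t\mu)$.

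\subsection{Organization of the proofs}

\begin{Proposition}\label{Proposition:Poles}
(i) For $0<z<1/q$, the function $F(z,\cdot)$ extends meromorphically to $\CC$.

(ii) Let $I=[t_0,t_1)$ with $t_1\leq\infty$. Let $z(t)$ and $s(t)$ be real-analytic on $I$. Assume that $z(I)$ lies in a compact subset of $(0,1/q)$, that $s(t)\geq s(t_0)=1$ on $I$, and that $s(t)\to\infty$ as $t\to t_1$. Then the germ of $F(z(t),s(t))$ at $t_0$ extends meromorphically to a complex neighborhood of $I$, and it has infinitely many poles on $I$.
\end{Proposition}

\begin{Proposition}\label{Proposition:Specialization}
Suppose that $\Phi(t\mu)$ is D-finite for one generic $\mu\in V_S$. Let $\xi:\CC\to V_S$ be a polynomial map with $\|\xi(0)\|_1<1$. Then $\Phi\circ\xi$ is tame at $0$.
\end{Proposition}

We grant these propositions for the rest of this section.

\subsubsection{Proof of Theorem \ref{Theorem:Ray}}
Apply Proposition \ref{Proposition:Poles} with $z(t)$ constant, $s(t)=t$ and $I=[1,\infty)$. \qed

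\subsubsection{Proof of Theorem \ref{Theorem:Main}}
Fix $0<z<1/q$ and put
$$\xi(s)=1-(1-sa)(1-zA)(1-sa^{-1}).$$
This element is supported in the ball of radius $3$. It is fixed by the linear anti-automorphism $\gamma\mapsto\gamma^{-1}$ of the group algebra. Thus $\xi(s)\in V_S$, and $\|\xi(0)\|_1=qz<1$. For small $s$ we have
\begin{eqnarray*}
\Phi(\xi(s))&=&\tau\left((1-sa^{-1})^{-1}(1-zA)^{-1}(1-sa)^{-1}\right)\\
&=&\sum_{i,j\geq0}g_{i-j}(z)\,s^{i+j}\;=\;\frac{2F(z,s)-g_0(z)}{1-s^2}.
\end{eqnarray*}
By Theorem \ref{Theorem:Ray} and Lemma \ref{Lemma:NotTame}, this function is not tame at $0$. By Proposition \ref{Proposition:Specialization}, no generic $\mu$ has a D-finite Green function. \qed

\subsubsection{Proof of Theorem \ref{Theorem:Integer}}
The matrix $P$ linearizes the product in \eqref{equation:Product}. Indeed, the upper right entry of $(1-tP)^{-1}$ is $t(1-tA)^{-1}(1-Nt(1+a))^{-1}$, and so
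$$\sum_{n=0}^\infty\tau(P^n(1,2))\,t^n=\frac{t}{1-Nt}\,F\left(t,\frac{Nt}{1-Nt}\right).$$
The right side is holomorphic near $[0,\frac{1}{2N}]$. Proposition \ref{Proposition:Poles}(ii) applies on $I=[\frac{1}{2N},\frac1N)$, since $N>q$. By Lemma \ref{Lemma:NotTame} the series is not D-finite.

The two-dimensional irreducible representation of $\mathfrak{S}_3$ gives a surjection $\QQ[\mathfrak{S}_3]\to\Mat_2(\QQ)$. Extend it to a homomorphism
$$\rho:\QQ[\Gamma\times\mathfrak{S}_3]\to\Mat_2(\QQ[\Gamma]).$$
Then $P$ has a preimage supported on $T=(\Sigma\cup\{1\})\times\mathfrak{S}_3$. The sum of the elements of $T$ lies in the kernel of $\rho$. Adding a large integer multiple of this sum and normalizing, we get a rational probability measure $\mu$ with support $T$ such that $\rho(\mu)=P/c$ for some $c>0$. Now
$$c^{-n}\tau(P^n(1,2))=\sum_{\kappa\in\mathfrak{S}_3}\rho(\kappa)(1,2)\;\mu^{*n}((1,\kappa)).$$
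D-finite series form a vector space stable under rescaling of $t$. Hence some $\gamma=(1,\kappa)$ has the required property. \qed

\subsubsection{Proof of Corollary \ref{Corollary:Converse}}
One direction is the theorem of Woess \cite{Woess}. For the other, suppose that $G$ is not virtually free. We claim that $G$ contains the fundamental group of a closed orientable surface of positive genus. For Coxeter groups this is proved in \cite{GLR}, and for limit groups in \cite{Wilton}. In the $3$-manifold case some prime summand is irreducible with infinite fundamental group. By geometrization, that summand either has $\ZZ^2$ in its fundamental group or is hyperbolic, and in the latter case \cite{KahnMarkovic} gives a surface subgroup.

If the genus is at least two, apply Theorem \ref{Theorem:Main}. If it is one, use the simple random walk on $\ZZ^2$. Its Green function $\sum_n\binom{2n}{n}^2(t/4)^{2n}$ diverges logarithmically at $t=1$, so it is not algebraic. \qed

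\section{Block inversion along the axis}\label{section:Axis}

We eliminate the vertices off the axis, and then use planarity to study the resulting Schur complement. In this section $0<z<1/q$.

\subsection{The Schur complement}

\subsubsection{Excursions}
An {\em excursion} is a walk of length at least $2$ whose endpoints are on the axis and whose other vertices are not. Let $k_n(z)$ be the sum of $z^{|\pi|}$ over the excursions from $1$ to $a^n$. Then $k_{-n}=k_n$ and $0\leq k_n\leq g_n$. Put
\begin{eqnarray}
\nonumber K(z,s)&=&\sum_{n=1}^\infty k_n(z)s^n,\\
\label{equation:Hdef}
H(z,s)&=&1-k_0(z)-z(s+s^{-1})-K(z,s)-K(z,s^{-1}),\\
\label{equation:Mdef}
M(z,s)&=&\sum_{n\in\ZZ}g_n(z)s^n\;=\;F(z,s)+F(z,s^{-1})-g_0(z).
\end{eqnarray}

\subsubsection{The inversion formula}
Cut a walk from $1$ to $a^n$ at its first return to the axis. Invariance under $a$ gives
$$g_n=\delta_{0n}+z(g_{n-1}+g_{n+1})+\sum_{j\in\ZZ}k_jg_{n-j}.$$
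Therefore
\begin{equation}\label{equation:Schur}
H(z,s)M(z,s)=1\qquad\mbox{for }qz<|s|<1/(qz).
\end{equation}
In matrix terms, the Schur complement of $1-zA$ on the axis is a Toeplitz matrix with symbol $H$.

\subsubsection{Remark}
On a tree every excursion ends where it began. Then $K=0$, and \eqref{equation:Schur} makes $(g_n)_{n\geq0}$ a geometric sequence. This is the counterpart of the recursions in \cite[\S3 and \S5]{Anderson}.

\subsection{Positivity of minors}

\begin{Lemma}\label{Lemma:Minors}
Let $0\leq i_1<\dots<i_m$ and $1\leq j_1<\dots<j_m$. Then
$$\det_{\alpha,\beta=1}^m k_{i_\alpha+j_\beta}(z)$$
is a power series in $z$ with nonnegative coefficients. It is nonzero if there are pairwise vertex-disjoint excursions from $a^{-i_\alpha}$ to $a^{j_\alpha}$, for $\alpha=1,\dots,m$, all on the right side of the axis.
\end{Lemma}
\noindent This is an instance of the total positivity theorem of \cite{Fomin}.
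\proof Write $u_\alpha=a^{-i_\alpha}$ and $v_\beta=a^{j_\beta}$. Each excursion stays on one side of the axis. By reflection, those from $u_\alpha$ to $v_\beta$ on the right side have total weight $k_{i_\alpha+j_\beta}/2$.

Let $E$ be a finite set of vertices strictly to the right of the axis, and let $A_E$ be its adjacency matrix. Let $B$ be the adjacency matrix from the $u_\alpha$ to $E$, and $C$ that from $E$ to the $v_\beta$. The matrix $K_E=z^2B(1-zA_E)^{-1}C$ counts the excursions whose inner vertices lie in $E$. By the Schur complement formula,
$$\det\left[\begin{array}{cc}0&-zB\\-zC&1-zA_E\end{array}\right]=(-1)^m\det K_E\,\det(1-zA_E).$$

Expand the left side as a sum over permutations, and follow each permutation starting from the rows $u_\alpha$. This produces a family $\pi$ of vertex-disjoint self-avoiding excursions from $u_\alpha$ to $v_{\sigma(\alpha)}$, for some permutation $\sigma$ of $\{1,\dots,m\}$, together with a permutation of the set $E\setminus\pi$ of unused vertices. If $\pi$ has $r$ inner vertices, then it has total length $|\pi|=r+m$. It contributes the sign $(-1)^r\sgn\,\sigma$ and the product of entries $(-z)^{r+m}$. Hence
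\begin{equation}\label{equation:Fomin}
\det K_E=\sum_\pi(\sgn\,\sigma)\,z^{|\pi|}\,\frac{\det(1-zA_{E\setminus\pi})}{\det(1-zA_E)}.
\end{equation}

Suppose that $\alpha<\alpha'$ and $\sigma(\alpha)>\sigma(\alpha')$. Then $u_{\alpha'},u_\alpha,v_{\sigma(\alpha')},v_{\sigma(\alpha)}$ occur in this order on the axis. The two corresponding excursions lie in one closed half-plane and have interlaced endpoints, so they meet. Thus $\sigma$ is the identity in every term of \eqref{equation:Fomin}.

Now remove the inner vertices of $\pi$ from $E$ one at a time. By Cramer's rule, the ratio in \eqref{equation:Fomin} is a product of diagonal entries of matrices $(1-zA_{E'})^{-1}$ with $E'\subset E$. It therefore has nonnegative coefficients and constant term $1$. Finally, let $E$ exhaust the right side. Each coefficient of $\det K_E$ stabilizes, and both assertions follow. \qed

\begin{Lemma}\label{Lemma:Nested}
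For every $m$, the indices in Lemma \ref{Lemma:Minors} can be chosen so that the determinant is nonzero.
\end{Lemma}
\proof Let $n\geq1$, and let $Z$ be a finite set of vertices containing $a^{-n},\dots,a^n$. By induction on $m$, it is enough to find an excursion on the right side which avoids $Z$ and joins $a^{-i}$ to $a^j$ for some $i,j>n$.

Consider the right half of the hyperbolic circle with center $\mathrm{i}$ and radius $L\ell$. It joins $a^{-L}$ to $a^L$. If the integer $L$ is large, it meets no tile having a vertex in $Z$. The tiles on the right side which it does meet have connected union, so their edges form a connected graph. Take a walk in this graph from $a^{-L}$ to $a^L$. Since the walk avoids $Z$, two of its consecutive visits to the axis are at points $a^{-i}$ and $a^j$ with $i,j>n$. These points are not adjacent, so the part of the walk between them is the required excursion. \qed

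\begin{Proposition}\label{Proposition:Moments}
There is a unique positive measure $\nu_z$ on $[0,qz]$ such that
$$k_{n+1}(z)=\int\lambda^n\,d\nu_z(\lambda)\qquad\mbox{for all }n\geq0.$$
Its support is infinite.
\end{Proposition}
\proof By Lemma \ref{Lemma:Minors}, all principal minors of the symmetric matrices $(k_{i+j+1})_{i,j\geq0}$ and $(k_{i+j+2})_{i,j\geq0}$ are nonnegative. So both matrices are positive semidefinite. By Stieltjes' solution of the moment problem, a representing measure on $[0,\infty)$ exists. By \eqref{equation:Decay} it is supported on $[0,qz]$, and hence it is unique. If its support were finite, then $(k_{i+j+1})_{i,j\geq0}$ would have finite rank, contrary to Lemmas \ref{Lemma:Minors} and \ref{Lemma:Nested}. \qed

\section{Meromorphic continuation}\label{section:Continuation}

The arguments of \S\ref{section:Axis} apply equally to the square lattice. We now use negative curvature to show that $\nu_z$ is discrete.

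\subsection{A compact perturbation}

\subsubsection{A cocycle vanishing at infinity}
For $x\in\Gamma$ put $b(x)=\ell^{-1}\log|x\cdot\mathrm{i}|$. Then $b(1)=0$ and $b(ax)=b(x)+1$. So for each $\sigma\in\Sigma$ the function
$$\omega_\sigma(x)=b(x\sigma)-b(x)$$
is well defined on the coset space $Y=\langle a\rangle\backslash\Gamma$.

The hyperbolic gradient of $\log|w|$ has norm $(\mathrm{Im}\,w)/|w|=1/\cosh d$, where $d$ is the distance from $w$ to the axis. Edges have length $\ell$. Hence $|\omega_\sigma|\leq1$, and $\omega_\sigma(x)\to0$ as the distance from $x$ to the axis tends to infinity. Only finitely many cosets lie within a given distance of the axis, because $\langle a\rangle$ acts cocompactly on the axis. Thus $\omega_\sigma$ vanishes at infinity on $Y$.

\subsubsection{The twisted operator}
For $\theta\in\CC$ define an operator on $\ell^2(Y)$ by
$$(A_\theta f)(y)=\sum_{\sigma\in\Sigma}e^{\theta\omega_\sigma(y)}f(y\sigma).$$
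It depends holomorphically on $\theta$, and $\|A_\theta\|\leq qe^{|\mathrm{Re}\,\theta|}$. The difference $A_\theta-A_0$ is a finite sum of unitary operators, each followed by multiplication by a function vanishing at infinity. So $A_\theta-A_0$ is compact.

Let $o\in Y$ be the trivial coset. Whenever $1-zA_\theta$ is invertible, put
$$\widetilde M(z,\theta)=\left((1-zA_\theta)^{-1}\delta_o\right)(o).$$
The increments of $b$ along any walk from $1$ to $a^n$ add up to $n$. The Neumann series therefore gives, also for complex $z$,
\begin{equation}\label{equation:Twist}
\widetilde M(z,\theta)=\sum_{n\in\ZZ}g_n(z)e^{n\theta}=M(z,e^\theta)\qquad\mbox{if }q|z|e^{|\mathrm{Re}\,\theta|}<1.
\end{equation}

\begin{Lemma}\label{Lemma:Fredholm}
Let $z(t)$ and $\theta(t)$ be holomorphic on a connected open set $W\subset\CC$. Assume that $|z(t)|<1/q$ on $W$ and that $\theta$ vanishes somewhere in $W$. Then $1-z(t)A_{\theta(t)}$ is invertible off a discrete subset of $W$, and $\widetilde M(z(t),\theta(t))$ is meromorphic on $W$.
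\end{Lemma}
\proof We have $1-zA_\theta=(1-zA_0)(1-T)$, where
$$T=z(1-zA_0)^{-1}(A_\theta-A_0).$$
The operator $T$ is compact, depends holomorphically on $t$, and is zero where $\theta=0$. The analytic Fredholm theorem \cite[Thm. VI.14]{ReedSimon} states that for a holomorphic family of compact operators on a connected domain, if $1-T$ is invertible at one point, then it is invertible off a discrete set and its inverse is meromorphic. \qed

\subsection{Consequences for fixed $z$}

\subsubsection{Proof of Proposition \ref{Proposition:Poles}(i)}
Fix $0<z<1/q$. By Lemma \ref{Lemma:Fredholm}, $\widetilde M(z,\cdot)$ is meromorphic on $\CC$. By \eqref{equation:Twist} and the identity theorem it has period $2\pi\mathrm{i}$. Thus $M(z,\cdot)$ extends meromorphically to $\CC\setminus\{0\}$, and the equality $\widetilde M(z,\theta)=M(z,e^\theta)$ persists wherever $1-zA_\theta$ is invertible. Formula \eqref{equation:Mdef} now extends $F(z,\cdot)$ meromorphically to $|s|>qz$, and hence to $\CC$. \qed

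\begin{Proposition}\label{Proposition:Atoms}
For $0<z<1/q$, the restriction of $\nu_z$ to $(0,\infty)$ has the form
$$\sum_{j=1}^\infty w_j(z)\,\delta_{\lambda_j(z)},$$
where $w_j(z)>0$, $1>\lambda_1(z)>\lambda_2(z)>\cdots$, and $\lambda_j(z)\to0$. The functions $K(z,\cdot)$ and $H(z,\cdot)$ extend meromorphically to $\CC\setminus\{0\}$, with $HM=1$ and
\begin{equation}\label{equation:Cauchy}
K(z,s)=\int\frac{s\,d\nu_z(\lambda)}{1-s\lambda}.
\end{equation}
\end{Proposition}
\proof By \eqref{equation:Schur}, $H=1/M$ is meromorphic on $\CC\setminus\{0\}$. Then \eqref{equation:Hdef} extends $K(z,\cdot)$ meromorphically to $\CC$. Formula \eqref{equation:Cauchy} holds for small $s$ by Proposition \ref{Proposition:Moments}. Thus the Cauchy transform $\int(\zeta-\lambda)^{-1}d\nu_z(\lambda)$ agrees off $[0,qz]$ with $K(z,1/\zeta)$, which is meromorphic on $\CC\setminus\{0\}$.

By Stieltjes inversion, $\nu_z$ gives no mass to an open interval in $(0,\infty)$ which contains no pole of this function. The poles can accumulate only at $0$. There are infinitely many atoms, because the support of $\nu_z$ is infinite. Both sides of \eqref{equation:Cauchy} are now meromorphic on $\CC$, so they agree everywhere. \qed

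\section{Poles along a curve}\label{section:Poles}

To finish the proof of Proposition \ref{Proposition:Poles} we must let $z$ vary. The point to check is that atoms of $\nu_z$ cannot disappear.

\subsection{Dependence of the atoms on $z$}

\begin{Lemma}\label{Lemma:Continuity}
Each of the functions $\lambda_j$ and $w_j$ is continuous on $(0,1/q)$.
\end{Lemma}
\proof For $m\geq1$ and $n\geq0$, Heine's formula for Hankel determinants gives
\begin{eqnarray*}
D_{m,n}(z)&:=&\det_{i,j=0}^{m-1}k_{n+i+j+1}(z)\\
&=&\frac{1}{m!}\int(y_1\cdots y_m)^n\prod_{i<j}(y_i-y_j)^2\,d\nu_z(y_1)\cdots d\nu_z(y_m).
\end{eqnarray*}
Put $\Lambda_m=\lambda_1\cdots\lambda_m$. The integrand vanishes unless the $y_i$ are distinct, and distinct points of the support have product at most $\Lambda_m$. Keeping only the $m$ largest atoms gives a lower bound. Thus
$$\Lambda_m^n\prod_{j\leq m}w_j\prod_{i<j\leq m}(\lambda_i-\lambda_j)^2\;\leq\;D_{m,n}\;\leq\;\Lambda_m^nD_{m,0},$$
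and so $\log\Lambda_m(z)=\lim_{n\to\infty}n^{-1}\log D_{m,n}(z)$.

By Lemma \ref{Lemma:Minors}, $D_{m,n}$ is a power series with nonnegative coefficients. Hence $\log D_{m,n}$ is a convex function of $\log z$. The finite limit $\log\Lambda_m$ is then convex on an open interval, and so it is continuous. Therefore each $\lambda_j$ is continuous.

The measures $\nu_z$ live on $[0,1]$ and have continuous moments, so they depend weakly continuously on $z$. Fix $z_0$ and $j$. Choose a continuous function $\psi$ equal to $1$ near $\lambda_j(z_0)$ and to $0$ outside a small interval around that point, whose closure contains no other point of the support. By continuity of the atoms, $w_j(z)=\int\psi\,d\nu_z$ for $z$ near $z_0$. So $w_j$ is continuous. \qed

\subsection{Proof of Proposition \ref{Proposition:Poles}(ii)}

\subsubsection{Continuation}
Put $\theta(t)=\log s(t)$. Choose a connected complex neighborhood $W$ of $I$ on which $z$ and $\theta$ are holomorphic and $q|z|<\min(1,|s|)$. By Lemma \ref{Lemma:Fredholm}, the function $f(t)=\widetilde M(z(t),\theta(t))$ is meromorphic on $W$. By \eqref{equation:Mdef} and \eqref{equation:Twist}, the required continuation is
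$$f(t)-F(z(t),1/s(t))+g_0(z(t)).$$
The last two terms are holomorphic on $W$. It remains to find infinitely many poles of $f$ on $I$.

\subsubsection{Intervals between crossings}
Put $\beta_j(t)=s(t)\lambda_j(z(t))$ for $t\in I$. These functions are continuous, and $\beta_1>\beta_2>\cdots$. We have $\beta_j(t_0)<1$. Also $\beta_j(t)\to\infty$ as $t\to t_1$, since $\lambda_j$ is bounded below on $z(I)$ by a positive constant.

Fix $j\geq1$. Let $t'$ be the last time at which $\beta_j=1$. Then $\beta_{j+1}(t')<1$. Let $t''$ be the first time after $t'$ at which $\beta_{j+1}=1$. On the interval $I_j=(t',t'')$ we have
$$\beta_j>1>\beta_{j+1}.$$
In particular the intervals $I_1,I_2,\dots$ are pairwise disjoint.

\subsubsection{A change of sign}
By \eqref{equation:Cauchy} and Lemma \ref{Lemma:Continuity}, together with weak continuity of $\nu_z$, the function $K(z(t),s(t))$ is continuous on $I_j$. As $t$ decreases to $t'$, the atom $\lambda_j$ contributes
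$$\frac{s(t)\,w_j(z(t))}{1-\beta_j(t)}\longrightarrow-\infty.$$
The rest of the integral stays bounded, since $1-s(t)\lambda$ is bounded away from zero on the rest of the support. In the same way, as $t$ increases to $t''$, the atom $\lambda_{j+1}$ sends $K(z(t),s(t))$ to $+\infty$.

The other terms of \eqref{equation:Hdef} are continuous on all of $I$. Hence $H(z(t),s(t))$ is continuous on $I_j$ and runs from $+\infty$ to $-\infty$. It vanishes at some $t^*\in I_j$.

For $t\in I_j$ outside a discrete set, the operator $1-z(t)A_{\theta(t)}$ is invertible. For such $t$ we have $f(t)=M(z(t),s(t))$, and therefore
$$f(t)\,H(z(t),s(t))=1.$$
Thus $f$ is unbounded near $t^*$, and $t^*$ is a pole. There is such a pole in every $I_j$. This proves Proposition \ref{Proposition:Poles}. \qed

\section{Specialization and the end of the proof}\label{section:Specialization}

We prove Proposition \ref{Proposition:Specialization}. A differential equation at one generic measure first spreads to all of $V_S$. The leading coefficient of the resulting equation might vanish identically along the curve $\xi$. For that reason we work with tameness, which survives restriction even to such a curve.

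\subsection{From one measure to all measures}

Put $\Psi(t,x)=\Phi(tx)$. This function is holomorphic on
$$\Omega=\{(t,x)\in\CC\times V_S:\ |t|\,\|x\|_1<1\}.$$

\begin{Lemma}\label{Lemma:Spread}
If $\Phi(t\mu)$ is D-finite for a generic $\mu$, then
\begin{equation}\label{equation:ODE}
\sum_{j=0}^rp_j(t,x)\left(t\frac{\partial}{\partial t}\right)^j\Psi(t,x)=0
\end{equation}
on $\Omega$, for some $r\geq1$ and some polynomials $p_j$ with $p_r\neq0$.
\end{Lemma}
\proof Multiply the differential equation of $\Phi(t\mu)$ by a power of $t$, so that its operator takes the form $\sum_{i,j=0}^dc_{ij}t^i(t\,d/dt)^j$. Comparing coefficients gives
$$\sum_{i,j=0}^dc_{ij}\,(n-i)^j\phi_{n-i}(\mu)=0\qquad(n\geq0),$$
where $\phi_k=0$ for $k<0$.

Consider the matrix with entries $(n-i)^j\phi_{n-i}(x)$, with rows indexed by $n$ and columns by $(i,j)$. Each of its minors of size $(d+1)^2$ is a polynomial in $x$ with integer coefficients. It is homogeneous, because every term in its expansion has degree $\sum n-\sum i$. These minors vanish at $\mu$, so by genericity they vanish identically. The columns are therefore dependent over the field of rational functions on $V_S$. Clearing denominators gives \eqref{equation:ODE}. We have $r\geq1$ because $\Psi\neq0$. \qed

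\begin{Lemma}\label{Lemma:Tame}
If \eqref{equation:ODE} holds, then $\Psi$ is tame at every point of $\Omega$.
\end{Lemma}
\proof Let $R(t,x)$ be the squarefree part of $tp_r(t,x)$. Let $\Delta(x)$ be the product of the leading coefficient and the discriminant of $R$ with respect to $t$. Then $Q=\Delta R$ is a nonzero polynomial. The projection $(t,x)\mapsto x$ makes $\{Q\neq0\}$ a locally trivial bundle over $\{\Delta\neq0\}$. Its fibers are planes with the roots of $R(\cdot,x)$ removed, and \eqref{equation:ODE} is nonsingular on each fiber.

Let $(t(u),x(u))$, $0\leq u\leq1$, be a path in $\{Q\neq0\}$ starting in $\Omega$. The roots of $R(\cdot,x(u))$ are distinct, move continuously, and include $0$. So for small $\epsilon>0$ all the points $(\epsilon,x(u))$ lie in $\Omega\cap\{Q\neq0\}$. Choose a path $\eta_0$ from $\epsilon$ to $t(0)$ in the fiber over $x(0)$, staying inside $\Omega$. The bundle becomes trivial when pulled back to $[0,1]$. Hence $\eta_0$ extends to a continuous family of paths $\eta_u$ from $\epsilon$ to $t(u)$, with $\eta_u$ in the fiber over $x(u)$.

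For $x$ near $x(u)$, solve \eqref{equation:ODE} along $\eta_u$, with the initial data of $\Psi(\cdot,x)$ at $\epsilon$. Solutions of linear differential equations depend holomorphically on parameters, so this gives a holomorphic germ at $(t(u),x(u))$. For nearby values of $u$ the germs agree, since the paths are homotopic up to a short final segment. For $u=0$ the germ is that of $\Psi$. This is the required continuation. \qed

\subsection{Restriction of tame germs}

The next lemma is a special case of the results of \cite{Khovanskii}.

\begin{Lemma}\label{Lemma:Restriction}
Let $f$ be tame at $p\in\CC^m$, and let $\chi:\CC\to\CC^m$ be a polynomial map with $\chi(0)=p$. Then $f\circ\chi$ is tame at $0$.
\end{Lemma}
\proof Let $Q_0$ be a polynomial witnessing that $f$ is tame. The function $f(\chi(s)+y)$ of $(s,y)\in\CC\times\CC^m$ is tame at the origin, as witnessed by the nonzero polynomial $Q_0(\chi(s)+y)$. We set the coordinates of $y$ equal to zero one at a time. So it suffices to prove the following: if $g(w,y)$ is tame at the origin of $\CC^k\times\CC$, then $g(w,0)$ is tame at the origin of $\CC^k$.

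Let $Q$ and a polydisc $\Omega'\times\Omega''$ witness that $g$ is tame. Write $Q=y^eQ_1$, where $e\geq0$ and $Q_1(w,0)$ is not identically zero. Let $w(u)$, $0\leq u\leq1$, be a path starting in $\Omega'$ along which $Q_1(w,0)\neq0$. By compactness we can choose $\delta>0$ and a chain of open balls $B_0,\dots,B_L$, covering consecutive pieces of the path, such that each set
$$W_i=B_i\times\{0<|y|<\delta\}$$
lies in $\{Q\neq0\}$, and $B_0\times\{|y|<\delta\}\subset\Omega'\times\Omega''$.

Start with $g^{(0)}=g$ on $W_0$. Suppose that $g$ has been continued through $W_0,\dots,W_i$ to a single-valued function $g^{(i)}$ on $W_i$. By tameness, its germs in $W_i\cap W_{i+1}$ can be continued along all paths in $W_{i+1}$. The set $W_i\cap W_{i+1}$ is connected. It contains a loop generating $\pi_1(W_{i+1})\cong\ZZ$, along which $g^{(i)}$ has no monodromy. By the monodromy theorem, $g^{(i)}$ continues to a single-valued function $g^{(i+1)}$ on $W_{i+1}$.

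The functions
$$w\longmapsto\frac{1}{2\pi\mathrm{i}}\oint_{|y|=\delta/2}g^{(i)}(w,y)\,\frac{dy}{y}$$
are holomorphic on the balls $B_i$ and agree on consecutive overlaps. The first of them is $g(w,0)$, by Cauchy's formula. So $g(w,0)$ can be continued along the given path. \qed

\subsection{Proof of Proposition \ref{Proposition:Specialization}}

The point $(1,\xi(0))$ lies in $\Omega$. By Lemmas \ref{Lemma:Spread} and \ref{Lemma:Tame}, $\Psi$ is tame at that point. Apply Lemma \ref{Lemma:Restriction} with $\chi(s)=(1,\xi(s))$. It follows that $\Phi\circ\xi=\Psi\circ\chi$ is tame at $0$. This proves Proposition \ref{Proposition:Specialization}, which was the last ingredient needed for Theorem \ref{Theorem:Main}. \qed

\end{document}
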